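\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tg}{\mathbf t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fU}{\mathfrak U}
\newcommand{\ep}{\epsilon}
\newcommand{\vs}{\varsigma}

\title{Flexibility for the Three-Dimensional Euler Equations up to $H^{5/6}$\\ via Moving Vortex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

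\begin{document}
\maketitle

\begin{abstract}
For every $s<5/6$ we construct weak solutions
$u\in C([0,1];H^s(\T^3))$ of the incompressible Euler equations whose kinetic
energy is not constant. Energy is known to be conserved for $s\ge5/6$, so the
Sulem--Frisch exponent is the exact threshold on the $L^2$-based Sobolev scale.
As in the schemes of Bru\`e--Colombo--Kumar and Nguyen--Wang, the Reynolds
stress is cancelled by the time-averaged momentum flux of traveling vortices.
Here the vortices are thin rings driven by a jet along their core. They solve
the Euler equations to arbitrary order in an irrotational background, and the
main error they leave behind is a vortex sheet.
\end{abstract}

\section{Introduction}

\subsection{The problem and the main result}

This paper concerns the Euler equations on $\T^3=(\R/\Z)^3$,
\begin{equation}\label{euler}
\partial_tu+\diver(u\otimes u)+\nabla p=0,\qquad \diver u=0 .
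\end{equation}
A weak solution is a field $u\in C([0,1];L^2)$ that satisfies \eqref{euler} in
distributions. Weak solutions in $C_tH^{5/6}_x$ conserve the energy
$\frac12\int|u|^2$; see \cite{SF,CCFS}. We prove that the exponent $5/6$ cannot
be lowered.

\begin{theorem}[Flexibility]\label{main}
Let $0<s<5/6$. Let $u_0\in C^\infty(\T^3\times[0,1])$ be divergence free with
zero spatial mean, and suppose that it solves \eqref{euler} at all times
outside a compact set $\mathcal I\subset(0,1)$. For every $\varepsilon>0$ there
is a weak solution
\[
u\in C([0,1];H^s(\T^3))
\]
such that $u(t)=u_0(t)$ whenever $\dist(t,\mathcal I)\ge\varepsilon$, and
$\sup_t\|u(t)-u_0(t)\|_{H^{-1}}\le\varepsilon$.
\end{theorem}

\subsection{Interpretation and consequences of the theorem}

In particular, $C_tH^s_x$ contains nonzero solutions with compact support in
time. By local well-posedness, it also contains solutions joining any two
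smooth, mean-zero, divergence-free states exactly. The theorem determines the
threshold for energy conservation on each of the scales
$W^{\alpha,p}=B^\alpha_{p,p}$ with $2\le p\le3$.

\begin{theorem}[Sharp threshold]\label{threshold}
Let $2\le p\le3$ and $0<\alpha<1$. All weak solutions in
$C([0,1];W^{\alpha,p}(\T^3))$ conserve energy if and only if
\[
\alpha\ge\frac3p-\frac23 .
\]
For $H^s$ the condition is $s\ge5/6$.
\end{theorem}

In the $\beta$-model of turbulence \cite{FSN}, these are the exponents of a
cascade concentrated on a set of dimension zero.

\subsection{Background and related work}

Constantin, E, and Titi \cite{CET} proved energy conservation in
$L^3_tB^\alpha_{3,\infty}$ for $\alpha>1/3$. Cheskidov, Constantin, Friedlander,
and Shvydkoy \cite{CCFS} extended it to $L^3_tB^{1/3}_{3,q}$ with $q<\infty$,
which includes $L^3_tH^{5/6}$. The exponent $5/6$ goes back to Sulem and Frisch
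\cite{SF}. On the H\"older scale, the convex integration method of De Lellis and
Sz\'ekelyhidi \cite{DS} led to Isett's proof \cite{Is} that $1/3$ is sharp; see
also \cite{BDSV}.

Buckmaster and Vicol \cite[Section~8]{BV} asked how far above $1/3$
nonconservation persists on the $L^2$ scale. Buckmaster, Masmoudi, Novack, and
Vicol \cite{BMNV} reached every $s<1/2$. They pointed out the gap to $5/6$ and
described an obstruction to their method at $1/2$. Novack and Vicol \cite{NV}
added high integrability in the same range of $s$, and Giri, Kwon, and Novack
\cite{GKN} developed an $L^3$ framework. To our knowledge, $s<1/2$ is the best
range in the literature.

Our starting point is the paper of Nguyen and Wang \cite{NW} on the
Navier--Stokes equations, which adapts the planar moving-dipole scheme of
Bru\`e, Colombo, and Kumar \cite{BCK} to Hill's vortex. We borrow their central
idea. A vortex that travels at its own speed produces no leading-order error,
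and its momentum flux, averaged along its path, is a prescribed rank-one stress.
A temporal corrector then absorbs the difference between the flux and its
average. Thin rings are mentioned in \cite{NW} as a possible alternative profile
for the viscous problem.

The leading-order motion of a filament with axial flow is classical
\cite{MS,CT}. High-order approximations of planar vortices appear in \cite{Ga}.
Time scales that depend on the point are used in \cite{BMNV}, and concentration
of errors in time in \cite{Is,CL}. Counting local scales to obtain Sobolev
regularity is familiar from convex integration in elasticity \cite{RZZ}.

\subsection{Moving vortex rings and the critical scaling}

This subsection is motivation only. A stress of size $U^2$ at length scale $r$
calls for a velocity of size $U$, so its cost in $H^s$ is $\int U^2r^{-2s}$. A
small vortex of diameter $r$ deposits momentum at scale $r$. This leaves a
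stress of relative size $r$ and cost $r^{1-2s}$, which is small only for
$s<1/2$.

A ring of fixed radius carries its momentum on the whole disc that it spans,
however thin its core is. When its circulation changes along its path, it leaves
a vortex sheet. A family of sheets with spacing $h$ and bounded total strength
is smoothed out by a stress of size $h^2$, at cost $h^{2-2s}$.

The limit $5/6$ comes from creating the cores and changing their strength. A
structure of size $r$ and lifetime $\tau$ transfers energy at the rate
$r^5/\tau^3$. A rate of order one means $\tau=r^{5/3}$, and the squared $H^s$
norm of the structure is then $r^{5/3-2s}$. We arrange all concentrated errors
to obey this scaling.

\subsection{Strategy of the construction}

A Reynolds flow is equipped with a length scale and a time scale at every point.
After rescaling, each space--time cell presents the same problem, so one step
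with fixed parameters can be iterated. In each cell, rings traveling in six
directions cancel the stress. Small point-like stresses cancel the far field of
the temporal corrector, which keeps the perturbation inside the cell.

A ring follows the irrotational part of the background flow. The rotational
part, which the induction keeps much smaller, is removed from a tube around the
ring. Cores are switched off briefly when the circulation changes and when two
rings meet. Random offsets spread these events over time and give estimates that
are uniform in $t$.

\subsection{Organization of the paper}

Section~2 constructs the ring, and Section~3 switches it on and off. Section~4
states the iteration step and defines the new flow. Section~5 contains the
estimates, and Section~6 proves the theorems. Section~7 lists some remaining
questions.

It suffices to treat $s>1/2$. Throughout,
\[
\kappa=\tfrac1{100}\left(\tfrac56-s\right),\qquad N=\lceil10/\kappa\rceil,\qquad K=1000N .
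\]
We write $v\odot w=v\otimes w+w\otimes v$, and $A\equiv B$ if $A-B$ is a scalar
function times $\Id$. The Leray projection is $\PP$. A \emph{flux pair} $(v,F)$
consists of a divergence-free field and a symmetric tensor with
$\partial_tv+\diver F=0$. The operators
\begin{align*}
\mathcal Df&=\nabla f+\nabla f^T-(\diver f)\Id,\\
\mathcal E(G)&=\Delta G-\nabla\diver G-(\nabla\diver G)^T+(\diver\diver G)\Id
\end{align*}
satisfy $\diver\mathcal Df=\Delta f$ and, for symmetric $G$,
$\diver\mathcal E(G)=0$.

\section{A thin vortex ring with axial flow}

\subsection{The circular filament}

Let $C(t)=C(0)+te$ be a circle of radius $L$ moving along its unit axis $e$, and
let $D(t)$ be the flat disc that it bounds. Write $\delta_C$ and $\delta_D$ for
length and area measure. Set
\[
u_C=-\PP(e\,\delta_D),\qquad \Theta_C=L\,\tg\otimes\tg\,\delta_C ,
\]
where the unit tangent is oriented so that $\curl u_C=\tg\,\delta_C$. Since
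$\diver\Theta_C=\diver((\Id-e\otimes e)\delta_D)$, we have
\begin{equation}\label{circle}
\partial_tu_C=\PP\diver(e\otimes e\,\delta_D)=-\PP\diver\Theta_C .
\end{equation}
We need an Euler flow close to $\theta\Gamma u_C$, with $\theta$ small, whose
quadratic term supplies $\theta\Gamma\Theta_C$. A jet along the core will do
this.

\subsection{The ring in an irrotational background}

A \emph{column} is a field $v_\vartheta(\rho)e_\vartheta+v_3(\rho)e_3$ in
cylindrical coordinates. It is a steady Euler flow with pressure
$-\int_\rho^\infty v_\vartheta^2\,d\rho/\rho$. We transplant columns to a closed
curve $\gamma(t,\sigma)$, $\sigma\in\R/2\pi\Z$, by means of its Frenet frame
$(n_1,n_2,\tg)$. The curve is parametrized with
$|\partial_\sigma\gamma|=L_\gamma(t)$. We put $\lambda=(L/L_\gamma)^{1/2}$ and
$\rho=\dist(x,\gamma(t))$.

Below, $C_L$ denotes a constant times a power of $1/L$. The letter $\fm$ denotes
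a power $\theta^{-C}$ whose exponent depends on $s$ but not on the integer $M$.

\begin{proposition}[Thin ring]\label{ring}
Let $0<L,\Gamma\le1$. On a time interval of length at most one, let
$V=\theta V_0$ be smooth, divergence free, and curl free in a ball that contains
the unit neighborhood of each $C(t)$. Let $M$ be large in terms of $s$, let
$\theta$ be small, and put $\ep=\theta^M$. Then there are curves
$\gamma=C+O(\theta|\log\theta|)$ in $C^\infty$, and a flux pair $(v,F)$ in a
slightly smaller ball, with the following properties.
\begin{enumerate}
\item[(i)] The field $v$ is Lipschitz. It is curl free outside a solid torus
$\mathcal T(t)$ and smooth up to $\partial\mathcal T$ from both sides. The
surface $\partial\mathcal T$ moves with $v+V$ up to $O(\ep^K)$. There are
coordinates
\[
x=\gamma+\lambda(y_1n_1+y_2n_2)+\ep^2e_*(t,\sigma,y/\ep)
\]
in which $\mathcal T=\{|y|<\ep\}$. Here $e_*=O(\fm)$ with its derivatives, and
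$e_*=0$ for $|y|\ge2\ep$.
\item[(ii)] $F\equiv v\otimes v+V\odot v+F_1$, where $F_1=O(\ep^K)$ in
$C^{N+5}_tH^{-N-8}_x$.
\item[(iii)] For $\rho\le L/2$ we have $v=v^0+v^1$, where $v^0$ is a
transplanted column and
\[
|v^0|\lesssim\frac\theta{\rho+\ep}+\frac{\theta^{1/2}}\ep\mathbf 1_{\mathcal T},
\qquad
|v^1|\le C_L\theta|\log(\rho+\ep)|+\frac{\fm\ep}{\rho+\ep}.
\]
On either side of $\partial\mathcal T$, these bounds persist under $N+8$
derivatives chosen among $\partial_t$, $\partial_\sigma$, and
$(\rho+\ep)\nabla_y$.
\item[(iv)] In distributions, and with $N+5$ time derivatives,
\[
v=\theta\Gamma u_C+o(\theta),\qquad v\otimes v=\theta\Gamma\Theta_C+o(\theta).
\]
\end{enumerate}
The statement is uniform when $L$ and $\Gamma$ are bounded below and $V_0$ is
bounded in $C^\infty$.
\end{proposition}

\begin{proof}
In Steps 1--4, $\gamma$ is any family of curves near $C$, $\ep$ is a formal
parameter, and $y$ is measured in units of $\ep$.

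\emph{Step 1: the ansatz.}
The map $\gamma+\ep\lambda(y_1n_1+y_2n_2)$ has Jacobian
$\ep^2L(1-\ep\lambda\varkappa y_1)$, where $\varkappa$ is the curvature.
Reparametrizing $y_1$ gives a map $X^0$ with Jacobian $\ep^2L$. Let
\[
X=X^0\circ\exp Y,\qquad Y=Y^y\cdot\nabla_y+\ep Y^3\partial_\sigma ,
\]
where $Y$ is divergence free and has zero average under rotations of $y$. With
$\xi=|y|^2/2$ and polar angle $\vartheta$, let the vorticity be the closed
two-form
\[
\omega=X_*\Bigl[\mathbf 1_{\{\xi<\iota\}}
\bigl(dk\wedge d\vartheta+\ep^{-1}q\,d\sigma\wedge d\xi\bigr)\Bigr],
\]
and let $v$ be its Biot--Savart field. The unknowns are $Y$, $k(t,\xi,\sigma)$,
$q(t,\xi,\sigma)$, and $\iota(t,\sigma)$. They are power series in $\ep$, with
coefficients that are smooth on $|y|\le1$ and polynomial in $\log\ep$. The
leading terms are
\[
Y_0=0,\qquad k_0=\frac{\theta\Gamma}{2\pi}\mathsf k(\xi),\qquad
q_0=\Bigl(\frac{12\,\theta\Gamma L^3}\pi\Bigr)^{1/2},\qquad\iota_0=\frac12 .
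\]
Here $\mathsf k/\xi$ is smooth and positive, and $\mathsf k=1$ for $\xi\ge1/4$.
For $n\ge1$ we require $k_n=q_n=0$ for $\xi\ge1/4$, and $k_n=0$ at $\xi=0$.

The Jacobian of $X$ is constant, so the field
\[
Z=\ep^2X^*(v+V-\partial_tX\circ X^{-1})=Z^y\cdot\nabla_y+\ep Z^3\partial_\sigma
\]
is divergence free. Its rotational average therefore has the form
\[
\bar Z=\Omega\,\partial_\vartheta+\ep(\psi_\xi\partial_\sigma-\psi_\sigma\partial_\xi),
\qquad\psi|_{\xi=0}=0 .
\]
Write $\{f,g\}=f_\xi g_\sigma-f_\sigma g_\xi$. We solve
\begin{gather}
Z-\bar Z=\nu(t,\sigma)\cdot\nabla_y,\label{nonaxi}\\
\ep k_t+\{\psi,k\}=0,\qquad
\ep q_t+\{\psi,q\}=\{k,\Omega\},\qquad
\ep\iota_t+\partial_\sigma[\psi(t,\iota,\sigma)]=0,\label{axi}
\end{gather}
with an additional unknown $\nu\in\R^2$. Equations \eqref{axi} say that $X^*\omega$
is transported by $\ep^{-2}\bar Z$. Hence $\omega$ is transported by $v+V$ as
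soon as $\nu=0$.

\emph{Step 2: expansion of the velocity.}
Consider the Biot--Savart integral for $\ep\,v\circ X$, and let $z$ be the
difference of the two values of $\sigma$. Split the integral smoothly at
$|z|\simeq\ep$. After rescaling $z$, the inner part is the potential of a smooth
density on a smooth domain, both depending smoothly on $\ep$. By Schauder
theory it is smooth up to the boundary from either side, jointly with the
parameters. In the outer part the integrand has the form
$\ep z^{-2}f_\pm(z,\ep/z)$ with $f_\pm$ smooth. Taylor's formula in both
arguments gives an expansion in $\ep^n$, $n\ge0$, and $\ep^n\log\ep$, $n\ge1$.
The expansion may be differentiated in all variables and parameters.

The term of order zero is the field of the straight vortex with the same
cross-section. Thus
\[
\Omega_0=\frac{k_0}{2\lambda^2\xi}>0,\qquad
\psi_0'=L_\gamma^{-2}q_0\bigl(\tfrac12-\xi\bigr),
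\]
and the equations hold at order zero. Moreover, the unknowns of order $n$ enter
$Z_n$ only through the linearization at this straight column. That operator
commutes with rotations and treats $(t,\sigma)$ as parameters. We can therefore
solve \eqref{nonaxi} and \eqref{axi} separately at each order, regarding all
lower-order terms as known.

\emph{Step 3: equation \eqref{nonaxi}.}
A displacement $Y$ changes the pulled-back velocity of the column by
\[
\PP(Y\times\omega^0)+Y\cdot\nabla v^0-v^0\cdot\nabla Y .
\]
The axial component is $-\Omega_0\partial_\vartheta Y^3$, which determines
$Y_n^3$. The constraint $\diver_yY^y_n=-\partial_\sigma Y^3_{n-1}$ fixes $Y_n^y$
up to a term $\nabla^\perp g$. The remaining planar residual is divergence free
in $y$, because $Z-\bar Z$ is divergence free and \eqref{nonaxi} holds at order
$n-1$. Passing to stream functions, we must solve
\begin{equation}\label{fredholm}
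f-\Delta^{-1}(Pf)=\text{known}+\text{(a linear function determined by $\nu_n$)}
\end{equation}
on the unit disc, with zero angular mean. Here $f=\Omega_0\partial_\vartheta g$.
In terms of $r=|y|$, $w=r\Omega_0$, and $\zeta=(rw)'/r$, the potential is
$P=\zeta'/w$. It is smooth and compactly supported.

The operator in \eqref{fredholm} is Fredholm of index zero. An element of its
kernel extends to a decaying solution of $\Delta f=Pf$ on $\R^2$. If
$f=w\,f_m(r)e^{im\vartheta}$, then
\[
(rw^2f_m')'=(m^2-1)\,w^2f_m/r .
\]
Integration against $\bar f_m$ gives $f_m=0$ for $|m|\ge2$, and $f_m$ constant
for $|m|=1$. So \eqref{fredholm} is solvable exactly when its right side is
orthogonal to $\partial_1\zeta$ and $\partial_2\zeta$. Since $\int\zeta\ne0$,
there is a unique $\nu_n$ for which this holds. We take $f$ orthogonal to the
kernel.

\emph{Step 4: equations \eqref{axi}.}
Up to known terms,
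\[
\Omega_n=\frac{k_n}{2\lambda^2\xi},\qquad
L_\gamma^2\,\partial_\xi\psi_n=q_0\iota_n+\int_\xi^{1/2}q_n .
\]
The parts of \eqref{axi} with zero mean in $\sigma$ prescribe the corresponding
parts of
\[
\psi_0'k_n-k_0'\psi_n,\qquad
\psi_0'q_n-k_0'\Omega_n+\Omega_0'k_n,\qquad
\psi_n|_{\xi=1/2}.
\]
The first two data are supported in $\xi\le1/4$, where
$\psi_0'\simeq\theta^{1/2}$, and the first vanishes at $\xi=0$. The third
equation expresses $\iota_n$, and hence $\psi_n$, in terms of $q_n$. The first
then gives $k_n$. Since $k_0,\Omega_0=O(\theta)$, the second becomes
\[
(1+\theta\mathcal K)q_n=\text{known},
\]
where $\mathcal K$ is bounded and gains a derivative. For small $\theta$ this has
a smooth solution, and the support conditions are preserved.

It remains to choose the $\sigma$-means. Averaging \eqref{axi} gives
\[
\ep\langle k\rangle_t=-\partial_\xi\langle\psi k_\sigma\rangle,\qquad
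\ep\langle q\rangle_t=\partial_\xi\langle k\Omega_\sigma-\psi q_\sigma\rangle,\qquad
\langle\iota\rangle_t=0 .
\]
The right sides involve only products of two mean-free parts, each of which is
$O(\ep)$. Their coefficients of order $n+1$ are therefore known by now. We
obtain the means of order $n$ by integrating in time from zero data. This closes
the induction.

Each step divides only by a fixed power of $\theta$. Thus every coefficient is a
power of $\theta^{-1/2}$ times a smooth function of $\theta^{1/2}$, $V_0$, and
$\gamma$, with a finite loss of derivatives.

\emph{Step 5: the curve.}
Let $\mathcal N=\ep^{-1}\lambda(\nu^1n_1+\nu^2n_2)$. The formal solution satisfies
\[
\partial_tv+\diver(v\otimes v)+\omega\times\bigl(V-\ep^{-2}X_*(\nu\cdot\nabla_y)\bigr)+\nabla p=0 .
\]
Test this equation with a divergence-free field and take the coefficient of
$\ep^0$. The vorticity contributes $\theta\Gamma\tg\,\delta_\gamma$. In
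$v\otimes v$, the jet contributes $T\,\tg\otimes\tg\,\delta_\gamma$, with
\[
T=2\pi\lambda^2L_\gamma^{-2}q_0^2\int_0^{1/2}(\tfrac12-\xi)^2d\xi
=\theta\Gamma L^4L_\gamma^{-3}.
\]
The product of the jet and the swirl has zero angular mean. The rest of
$v\otimes v$ contributes $O(\theta^2|\log\ep|)$. A nonzero force carried by a
curve is not a gradient. Writing $\tg'$ for the arclength derivative, we obtain
at this order
\[
\theta\Gamma\,\tg\times(V-\mathcal N-\dot\gamma)+T\tg'=O(\theta^2|\log\ep|).
\]

Now truncate all series at a large order $n_0=n_0(s)$, and put $\ep=\theta^M$.
All retained coefficients are $O(\fm)$. For large $M$ it follows that
\[
\mathcal N=(V-\dot\gamma)^\perp-L^4L_\gamma^{-3}\,\tg\times\tg'+\theta\mathcal Q[\gamma].
\]
The map $\mathcal Q$ and its differential are $O(|\log\theta|)$, with a finite
loss of derivatives. For $\theta=0$, the moving circle solves $\mathcal N=0$. In
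terms of the Fourier coefficients $x_m,z_m$ of the radial and axial
displacements, the linearized equation is
\[
L\dot x_m=-m^2z_m,\qquad L\dot z_m=(m^2-1)x_m\quad(m\ne0),
\qquad \dot x_0=0,\qquad L\dot z_0=-4x_0 .
\]
Its propagator grows at most polynomially in $m$, so it has a right inverse on
$C^\infty$. Each correction by this fixed inverse gains a factor
$\theta|\log\theta|$. Finitely many corrections give
$\mathcal N=O(\ep^{n_0})$ in $C^{n_0}$.

\emph{Step 6: conclusion.}
Extend the coefficients smoothly beyond the unit disc. The equations then hold
to high order on $\{\xi\le\iota\}$ as well, by Taylor's formula. If $n_0$ is large
and $\fm\le\ep^{-1/2}$, the vorticity equation holds up to a distribution of size
$O(\ep^K)$. Apply the Biot--Savart operator to this error, cut off, and apply
$\mathcal D\Delta^{-1}$. This produces $F_1$ and proves (ii). Part (i) follows by
cutting off the difference between $X$, adjusted for $\iota$, and the normal
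coordinates.

For (iii), compare the Biot--Savart integral with that of the tangent column.
Consider the cross-section at distance $z$ along the curve, with
$\rho+|z|\ge4\ep$. Its vorticity has integral $\theta\Gamma\tg+O(\fm\ep)$, total
mass $O(\fm)$, and diameter $O(\ep)$. The two integrands therefore differ by
\[
O\bigl(C_L\theta(\rho+|z|)^{-1}+\fm\ep(\rho+|z|)^{-2}\bigr).
\]
The remaining cross-sections contribute $O(\fm)$ by Step~2. Integrating in $z$
gives (iii), and the same computation applies to derivatives. Finally, (iv)
follows from (iii) and the value of $T$.
\end{proof}

\section{The moving ring block}

\subsection{Localization of flux pairs}

Let $O$ be a bounded connected open set, and let $f$ be supported in a fixed
compact subset of $O$. A scalar $f$ with zero mean is the divergence of a field
supported in $O$. A vector $f$ with $\int f=\int x\times f=0$ is the divergence
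of a symmetric tensor supported in $O$. In both cases the solution is given by a
linear operator that is bounded on every $C^{k,1/2}$. For balls, see \cite{Bo}
and \cite[Section~11]{IO}; the general case follows by a chain of balls.

\begin{lemma}\label{cut}
Let $(v,F)$ be a flux pair near the support of $\chi\in C_c^\infty(\R^3)$. Suppose
that $\supp\nabla\chi\cap\supp(v,F)$ lies in a fixed compact subset of $O$. Then
there is a flux pair
\[
(\tilde v,\tilde F)=(\chi v+v^c,\chi F+F^c)
\]
with $v^c,F^c$ supported in $O$. The field $v^c$ is controlled by $v\cdot\nabla\chi$
and $\int x\times\chi v$, and $F^c$ by $\partial_tv^c+F\nabla\chi$. Moreover,
$\tilde v=\diver S$ for a symmetric $S$ that is controlled by $\tilde v$ and
supported in a ball containing $O\cup\supp\chi$. Hence
$(\zeta\tilde v,\zeta\tilde F-\zeta'S)$ is a flux pair for every $\zeta(t)$.
\end{lemma}

\begin{proof}
Solve $\diver v^c=-v\cdot\nabla\chi$ in $O$. Add a combination of three fixed
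divergence-free fields supported in $O$ to achieve $\int x\times\tilde v=0$. Also
$\int\tilde v=0$, since $\tilde v$ is divergence free with compact support. Thus
\[
\partial_t\tilde v+\diver(\chi F)=\partial_tv^c+F\nabla\chi
\]
is supported in $O$ and has zero force and torque. This gives $F^c$, and the
vanishing moments of $\tilde v$ give $S$.
\end{proof}

We use the norms
\[
\|f\|_n=\sum_{|\alpha|\le n}\sup_t\|\partial_{x,t}^\alpha f(t)\|_{C^{1/2}_x},
\]
and write $\|f\|_{n,\delta}$ for the same norm in the variables $(x,t)/\delta$.

\begin{lemma}\label{tube}
Let $\delta\ll L$. Let $(z,\Psi)$ be a flux pair within distance $20\delta$ of
$C(t)$, for $t$ within $20\delta$ of an interval $I$. There is a flux pair that
equals $(z,\Psi)$ when both distances are at most $4\delta$, and vanishes when
either exceeds $100\delta$. For this pair, the quantity
\[
\|z\|_{N+1,\delta}+\|\delta\nabla z\|_{N+1,\delta}+\|\Psi\|_{N,\delta}
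\]
is larger by at most a factor depending on $N$.
\end{lemma}

\begin{proof}
Pass to the frame of the circle, which replaces $\Psi$ by $\Psi-e\odot z$. Choose
balls of radius $10\delta$ centered on the circle and about $30\delta$ apart. In
each ball apply Lemma~\ref{cut}, with $\chi=1$ on the concentric ball of radius
$8\delta$. After subtracting the resulting pairs, the remainder vanishes in these
smaller balls.

For each arc between consecutive centers, apply the lemma to the remainder. Take
a cutoff that equals one on the $4\delta$-tube around the arc, except inside the
smaller balls, and vanishes outside the $5\delta$-tube. The set $O$ can then be a
hollow cylinder outside the $4\delta$-tube. Cut off all pieces in time and add
them. After rescaling by $\delta$, the geometry is uniform.
\end{proof}

\subsection{Definition of the block}

Fix a radial $\eta\in C_c^\infty(B_1)$ with integral one and vanishing moments of
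orders $1,\dots,K$. Let $\eta_a=a^{-3}\eta(\cdot/a)$. Convolution with $\eta_a$
preserves harmonic functions. Since $\partial_a\eta_a$ is radial with zero mass
and zero second moment,
\[
\partial_a\eta_a=a^3\Delta^2\tilde\eta_a\qquad\text{for some }\tilde\eta\in C_c^\infty(B_1).
\]

Let $\delta\ll\tau_2\ll L$ be independent of $\theta$, and put $a_0=\tau_2^{5/8}$
and $\hat a_0=\tau_2^{2/5}$. Let $[t_1,t_2]$, the \emph{flight}, have length between
$\tau_2$ and $1/2$. Apply Proposition~\ref{ring} on its $20\tau_2$-neighborhood,
with $M$ so large that every $\fm$ below is at most $\ep^{-\kappa/100}$. Define
\[
\langle t\rangle=\dist(t,[t_1,t_2]),\qquad
\vs=\ep^{8/5}+\min_i|t-t_i|,\qquad
\rho_*=\min(\delta,\vs^{5/8}).
\]
Choose a smooth radius $a(t)$, with
$|\partial_t^j\log a|\lesssim|\log\vs|\,\vs^{-j}$, such that
\begin{equation}\label{radius}
\begin{cases}
a=a_0,&\langle t\rangle\ge\tau_2,\\
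a\simeq\vs^{5/8},&\ep^{8/5}\le\langle t\rangle\le\tau_2,\\
a\simeq\ep^{6/5}(\ep/\rho_*)^{55},&\langle t\rangle\le\frac12\ep^{8/5},
\end{cases}
\end{equation}
and $a$ is monotone on the two remaining intervals. Then
\[
v_a=\eta_a*v,\qquad F_a=\eta_a*F-\dot a\,a^3\,\mathcal D\Delta\tilde\eta_a*v
\]
is a smooth flux pair. The \emph{block} is the flux pair
\begin{equation}\label{block}
(v_a-\eta_{a_0}*v,\;F_a-\eta_{a_0}*F).
\end{equation}
It vanishes for $\langle t\rangle\ge\tau_2$, and its velocity is supported in
$\rho\le2a_0$.

While the core is being formed, the force of the missing jet must be carried by
an error stress. We spread that stress over a wider tube, whose radius
$\hat a(t)\simeq\vs^{2/5}$ is smooth and equals $\hat a_0$ for
$\langle t\rangle\ge\tau_2$. The straight column $v^0$ and its mollification
$v^0_a$ are both steady Euler flows. If $p^0$ and $p_a^0$ are their pressures, the
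tensor
\[
R^0=v^0_a\otimes v^0_a+p_a^0\,\Id-\eta_a*(v^0\otimes v^0+p^0\,\Id)
\]
is therefore divergence free. Convolve it in the cross-section with
$\frac1{2\pi}\log(\rho/\hat a)$, cut off between $\rho=\hat a$ and
$\rho=2\hat a$, and transplant the result to $\gamma$. Call this tensor $G$. We
switch $G$ off smoothly in $0<\langle t\rangle<\frac12\ep^{8/5}$, so that it
vanishes during the flight.

The same recipe, applied to the circle and to the straight version of
$-\theta\Gamma\eta_{a_0}*\Theta_C$ in place of $R^0$, defines a tensor $G_C$. For
$\tau_2\le\langle t\rangle\le2\tau_2$ we have $G-G_C=o(\theta)$, and there we
interpolate from $G$ to $G_C$. The error of the ring is the traceless tensor
\[
R_{\rm ring}\equiv v_a\otimes v_a+V\odot v_a-F_a-\mathcal E(G).
\]

\subsection{Estimates for the building block}

Define
\begin{equation}\label{phi}
\phi=\min\bigl\{(\rho+\vs^{5/8})^{6/5},\;\vs^{3/5}+\rho^{3/2}\bigr\},\qquad
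E=\{\rho\le10\hat a_0,\ \vs\le20\tau_2\}.
\end{equation}
Let $\psi=\min\{1,(\rho+\ep)/\rho_*\}$ during the flight, and $\psi=1$ at other
times. Let
\[
\mathcal O=\{0<\langle t\rangle\le2\tau_2,\ \rho\le10\hat a_0\}
\cup\{\langle t\rangle=0,\ \rho\le3\delta\}.
\]

\begin{proposition}[Moving ring block]\label{blockest}
Suppose that the positive functions $\fr,\ft$ satisfy
\begin{equation}\label{hyp}
\fr\lesssim\phi^{1+\kappa},\quad \fr/\ft\gtrsim\phi^{-2/3-\kappa/4}\ \text{ on }E,
\qquad
\fr\lesssim\delta,\quad\fr/\ft\ge1\ \text{ for }\rho\le3\delta .
\end{equation}
Put $r'=\fr\psi^{60}$, $\tau'=\ft\psi^{10}$, and $D=\partial_t+(v_a+V)\cdot\nabla$.
Write $f\prec A$ if every derivative of $f$ made of $k$ factors $\nabla$ and $j$
factors $D$, with $j+k\le N+3$, is $\lesssim A\,r'^{-k}\tau'^{-j}$. Then, on
$\mathcal O$,
\begin{equation}\label{blockbounds}
R_{\rm ring}\prec\tau_2^{\kappa/20}\theta\Bigl(\frac{r'}{\tau'}\Bigr)^2,\qquad
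\curl v_a\prec\frac\theta{\tau'},\qquad
\nabla v_a\prec\frac{\theta}{\delta^2\tau'},
\end{equation}
and $\tau'(1+|v_a|)\lesssim\rho+a+\ep$. At the other points with
$\langle t\rangle\le2\tau_2$, we have $R_{\rm ring}=o(\theta)$ in $C^{N+3}$, and
$v_a=v$ is curl free with $|\partial_{x,t}^nv|\le C_L\theta\rho^{-1-n}$ for
$n\le N+4$.
\end{proposition}

\begin{proof}
Put $\bar\rho=\rho+a+\ep$. Since $a\ge\ep^{57}$, the term $\eta_a*F_1$ is
$O(\ep^{200})$ in $C^{N+3}$ and can be ignored.

\emph{Step 1: the cost of derivatives.}
Suppose first that $a\ge\ep$ or $\rho\ge5\ep$. By Proposition~\ref{ring}(iii), a
spatial derivative of a mollified quantity costs $\bar\rho^{-1}$, and $D$ costs
$(1+|v_a|)/\bar\rho$. When $D$ falls on $a$ or $\hat a$, it costs $|\log\vs|/\vs$.

Now let $a\le\ep$ and $\rho\le5\ep$. We claim that $\nabla$ costs $1/a$, while $D$
costs only $\fm\ep^{-2}$. In the coordinates of Proposition~\ref{ring}(i),
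consider the vector fields
\[
\partial_\vartheta,\qquad\ep\partial_\sigma,\qquad\ep^2\partial_t,\qquad
\ep^{-1}(|y|^2-\ep^2)\nabla_y .
\]
They are tangent to $\partial\mathcal T$, so they preserve the bounds on $v$ and
$\nabla v$. After an integration by parts, the commutator of a smooth vector field
with an averaging operator of width $a$ is another such operator. Thus the
mollified quantities keep their bounds under these fields and under $a\nabla$.

The surface $\partial\mathcal T$ moves with $v+V$ up to $O(\ep^K)$, and
$|v_a-v|\le\fm a\ep^{-2}$. Hence the component of $D$ normal to it is
$O(\fm\ep^{-2}(a+\dist(x,\partial\mathcal T)))$, together with its derivatives along
the above fields. So $D$ is $\fm\ep^{-2}$ times a combination of these fields and
$a\nabla$, with coefficients of the same regularity. This proves the claim.

\emph{Step 2: formation and removal of the core.}
Let $\langle t\rangle>0$, so that $a+\ep\simeq\vs^{5/8}$. In this step we suppress
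powers of $C_L$ and $|\log\phi|$, and powers of $\fm$ where
$\bar\rho\le\ep^{1/2}$. Their product is at most $\phi^{-\kappa/10}$. Where
$\bar\rho\ge\ep^{1/2}$, the terms containing $\fm$ are of lower order.

Proposition~\ref{ring}(iii) gives $|v_a|\lesssim\theta/\bar\rho$,
$|\nabla v_a|\lesssim\theta/\bar\rho^2$, and
\[
v_a\otimes v_a+V\odot v_a-\eta_a*F\equiv R^0+O(\theta/\bar\rho).
\]
The remainder collects the terms containing $v^1$ or $V$, and the effect of
curvature on the convolution. The jet has energy $O(\theta)$ per unit length, and
the moments of $\eta$ vanish, so
\[
|R^0|\lesssim\theta\bar\rho^{-2}\bigl((a+\ep)/\bar\rho\bigr)^K .
\]
It follows that $|\nabla^jG|\lesssim\theta\bar\rho^{-j}$ for $j\le2$. For the straight
column and without the cutoff, $\diver G=0$ and $\mathcal E(G)=R^0$. The cutoff
contributes $O(\theta\hat a^{-2})$, and curvature contributes $O(\theta/\bar\rho)$.
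The term of $F_a$ containing $\dot a$ is supported in $\rho\lesssim a+\ep$, because
$v$ is harmonic outside the core. Its size is
$\theta/\vs\simeq\theta\bar\rho^{-8/5}$. Altogether,
\[
|R_{\rm ring}|\lesssim\theta(\hat a^{-2}+\bar\rho^{-8/5})\lesssim\theta\phi^{-4/3}
\qquad\text{for }\rho\le2\hat a .
\]
This remains true while $G$ is being switched off. At those times
$a\simeq\ep^{6/5}$, so $R^0$ itself is $O(a^2\bar\rho^{-4})=O(\bar\rho^{-8/5})$.

For $\rho\le2\hat a$ we have $\phi^{5/3}\lesssim\min(\bar\rho^2,\vs)$ and
$\phi\lesssim\bar\rho$. Near the core we also have $\phi\lesssim a$. By Step~1 and
\eqref{hyp}, the derivatives are therefore admissible, and \eqref{blockbounds}
follows. For $\rho\ge2\hat a$ we have $v_a=v$, and $R_{\rm ring}$ is the
mollification error of $v\otimes v+V\odot v$. It contains the factor
$(a/\rho)^K\lesssim\vs^{K/5}$, which absorbs all derivatives.

\emph{Step 3: the flight.}
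If $\rho_*<\delta$, then $\phi\lesssim(\rho+\rho_*)^{6/5}$, and \eqref{hyp} gives
$\tau'\lesssim\bar\rho^{\,2+\kappa}$. If $\rho_*=\delta$, then
$\tau'\lesssim\delta(\bar\rho/\delta)^{10}$. In both cases $r'\lesssim\bar\rho$.
Together with Proposition~\ref{ring}(iii), this proves the velocity bounds for
$\rho\ge5\ep$. The stress there contains the factor $(a/\rho)^K\lesssim\ep^{K/5}$,
whereas $r'/\tau'\ge\ep^{50}$.

For $\rho\le5\ep$ we have $\psi\simeq\ep/\rho_*$ and $a\simeq\ep^{6/5}\psi^{55}$. In
either of the two cases, \eqref{hyp} yields
\[
r'\lesssim a,\qquad\tau'\lesssim\ep^{2+\kappa},\qquad
(r'/\tau')^2\gtrsim\ep^{-8/5-\kappa/2}\psi^{110}\simeq\ep^{-\kappa/2}a^2\ep^{-4}.
\]
On the other hand, $|\nabla v|\le\fm\ep^{-2}$ and $\eta_a*V=V$. The quadratic
commutator estimate gives $|R_{\rm ring}|\le\fm a^2\ep^{-4}$, and this bound also
covers the term containing $\dot a$. Step~1 completes the proof.
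\end{proof}

Step~2 also applies to the circle itself. Suppose that
$|\partial_t^j\Gamma|\lesssim\tau_2^{-j}$. Then
\begin{equation}\label{gap}
\theta\Gamma(t)\,\eta_{a_0}*\Theta_C+\mathcal E(G_C)
\end{equation}
is supported within $2\hat a_0$ of $C$. It obeys the first bound in
\eqref{blockbounds}, with $D=\partial_t$ and $\psi=1$, provided that the first two
inequalities in \eqref{hyp} hold with $\vs=\tau_2$ and $\rho=\dist(x,C)$.

\section{The iteration step}

The parameters are
\[
\ell=h^\kappa,\quad b=h/\ell,\quad U_0=b\ell^{-4},\quad
\tau_1=h^{n_1},\quad\tau_2=h^{n_2},\quad H=\delta^{-3},\quad\ep=\theta^M .
\]
We choose, in this order, $n_1$ large, $n_2$ large, $h$ small, a constant $W$
large, $\delta$ small, and $\theta$ small. All of them depend only on $s$ and stay
the same throughout the iteration. Constants in $\lesssim$, and constants named
$C_0$ or $C_1$, are independent of $h$. The exponent in $h^{-C}$ is independent
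of $n_1$ and $n_2$. Constants $C_h$ are independent of $W$, $\delta$, and $\theta$.

A \emph{Reynolds flow} is a smooth pair $(u,R)$ on $\T^3\times\R$, with $u$
divergence free and $R$ symmetric and compactly supported in $0<t<1$, such that
\[
\partial_tu+\diver(u\otimes u)+\nabla p=\diver R\qquad(0\le t\le1).
\]
Let $r,\tau:\T^3\times\R\to(0,10^{-4}]$ be Lipschitz functions, and put $U=r/\tau$.
Given a point $(x_0,t_0)$, let $X$ be the trajectory of $u$ through it, and let
$r_Q,\tau_Q,U_Q$ be the values of $r,\tau,U$ there. The \emph{cell} $Q$ centered
at this point is the chart
\[
(x,t)\longmapsto\bigl(X(t_0+\tau_Qt)+r_Qx,\ t_0+\tau_Qt\bigr).
\]
Write $Q_m=\{|x|<m,\ |t|<m\}$. In this chart, $u^Q=(u-\dot X)/U_Q$ and
$R^Q=R/U_Q^2$ solve the same equation, because $\ddot X$ is absorbed by the
pressure.

We call $(u,R,r,\tau)$ \emph{admissible} if
\begin{equation}\label{A1}
r|\nabla\log f|+\tau|(\partial_t+u\cdot\nabla)\log f|\le10^{-4}\qquad(f=r,\tau)
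\end{equation}
and, on $Q_{1000}$ for every cell,
\begin{equation}\label{A2}
\|\nabla u^Q\|_{N+1}\le H\theta,\qquad
\|\curl u^Q\|_{N+1}\le W\theta,\qquad
\|R^Q\|_N\le\theta .
\end{equation}
Its \emph{cost} is $\mathcal C(t)=\int_{\T^3}U^2r^{-2s}\,dx$.

\begin{proposition}\label{iteration}
There is a constant $C_*=C_*(s)$ with the following property. Let $(u,R,r,\tau)$
be admissible, and suppose that
\[
\mathcal C\le\mathsf C,\qquad U^2r^{3-2s}\le\mathsf A,\qquad
\inf\tau\ge C_*\exp\Bigl(-\frac{\mathsf C}{C_*\mathsf A}\Bigr).
\]
Let $I'$ be the closed $20\sup\tau$-neighborhood of the time support of $R$, and
suppose that $I'\subset(0,1)$. Then there is an admissible $(u',R',r',\tau')$ such
that:
\begin{enumerate}
\item $\mathcal C'\le\mathsf C/2$ and $U'^2r'^{\,3-2s}\le\mathsf A/4$;
\item $r'\le r$ and $\tau/C_*\le\tau'\le\tau/2$;
\item $\|u'-u\|_{C_tH^s}^2\le C_*\mathsf C$ and
$\|u'-u\|_{C_tH^{-1}}^2\le C_*(\sup r)^{2+2s}\mathsf C$;
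\item $u'=u$ and $R'=0$ at times outside $I'$.
\end{enumerate}
\end{proposition}

\subsection{Localization to cells}

By \eqref{A1}, $r$, $\tau$, and $U$ differ from their central values by at most a
factor two on each $Q_{1000}$. Choose a maximal family of cells centered in
$\supp R$ for which the sets $Q_{1/100}$ are disjoint. The sets $Q_{1/2}$ then
cover $\supp R$. By comparing volumes, each $Q_{10}$ meets a bounded number of
the others, which we call its neighbors. Neighboring charts differ by bounded
dilations and a translation whose velocity is $O(H\theta)$ in $C^{N+1}$. With
$A_Q=U_Q^2r_Q^{3-2s}$, bounded overlap gives
\begin{equation}\label{sumA}
\sum_{Q:\ Q_{10}\text{ meets time }t}A_Q\lesssim\mathcal C(t).
\end{equation}

A partition of unity splits $R$ into one piece for each cell. In the chart of
$Q$, this piece is $\theta S$, with $\supp S\subset Q_1$ and $\|S\|_N\lesssim1$. We
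work in this chart from now on.

On $Q_{10}$, solve the div--curl system to find a divergence-free field with the
same curl as $u^Q$ and with $\|\cdot\|_{N+1}\lesssim W\theta$. Subtract it from $u^Q$
and mollify in time at scale $1/H$. The result $V$ is divergence free and curl
free on $Q_9$, and
\begin{equation}\label{V}
\|u^Q-V\|_N\lesssim W\theta,\qquad \|V\|_{N+1}+\|\nabla V\|_{N+1}\lesssim H\theta .
\end{equation}
Moreover, $V/\theta$ is bounded in $C^\infty$ independently of $\theta$ and $Q$.

\subsection{Error decomposition}

Let $e$ range over unit vectors along the six axes of a regular icosahedron. The
tensors $e\otimes e$ form a basis of the symmetric matrices, and their sum is
$2\,\Id$. Write $S=\sum_ef_e\,e\otimes e$. Let $\bar f_e$ be the space--time
mollification of $f_e$ at scale $\ell$ by a kernel with $N$ vanishing moments.

Choose $m(L)=\ell^{-3}m_0(L/\ell)\ge0$, with $m_0\in C_c^\infty(1,2)$, such that
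\[
g_e=\int m(L)\,\delta_{D(L,e)}\,dL
\]
is a probability measure. Here $D(L,e)$ is the disc of radius $L$ centered at the
origin and normal to $e$. Let $0\le\Xi\in C_c^\infty(Q_{1.8})$ equal one on
$Q_{1.5}$, and define
\[
\mu_e=\sum_{n=0}^{N-1}(1-g_e*)^n\bar f_e+C_0\Bigl(\mathop{\ast}_{e'\ne e}g_{e'}\Bigr)*\Xi,
\qquad
\tilde S=\sum_e(g_e*\mu_e)\,e\otimes e .
\]
For large $C_0$ we have $\mu_e\ge0$. Also $\supp\mu_e\subset Q_2$,
$\|\mu_e\|_{C^1}\lesssim1$, and $\|\mu_e\|_{C^k}\lesssim_k\ell^{-k}$. The terms
containing $\Xi$ contribute a multiple of $\Id$ to $\tilde S$. The others
contribute $\bar f_e-(1-g_e*)^N\bar f_e$. Hence
\begin{equation}\label{S0}
S-\tilde S\equiv S_0,\qquad\|S_0\|_k\lesssim\ell^{N-k}\quad(k\le N).
\end{equation}

\subsection{Trajectories and time partition}

For each $e$, let $\mathbb L_e$ be a rotated copy of $\ell^2\Z^3$ in whose axes $e$ is
parallel to $(1,2^{1/3},4^{1/3})$. By Liouville's inequality, $|p\cdot e|\ge h^C$
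for all $p\in\mathbb L_e$ with $0<|p|\le20$. Let $z_e\in\R^3/\mathbb L_e$ be an offset,
to be chosen in Section~\ref{sec:offsets}.

We use all circles $C(t)$ with axis $e$, center $p+te$ for some
$p\in z_e+\mathbb L_e$, and radius $L\in h\Z\cap(\ell,2\ell)$. Each circle is kept
while $(p+te,t)\in Q_3$. There are $O(\ell^{-6})$ centers. Distinct circles with
the same $e$ stay at least $h^C$ apart. The ideal circulation is
\[
\Gamma_C^*(t)=\ell^6h\,m(L)\,\mu_e(p+te,t),\qquad
\Gamma_C^*+|\dot\Gamma_C^*|\lesssim h .
\]
The circulation of an actual ring must be constant. Let $T_k=T_0+k\tau_1$, where
$T_0$ is another offset. Let $\Gamma_C=\Gamma_C^*(T_k)$ on $[T_k+\tau_2,T_{k+1}]$,
and interpolate on $[T_k,T_k+\tau_2]$ by a fixed smooth monotone profile. Set
\[
\Pi=\sum_C\Gamma_C\,e\otimes e\,\delta_{D_C(t)},\qquad J=\eta_1*(\Pi-\tilde S).
\]

\begin{lemma}[Orbit averaging]\label{average}
For all $j,k$ we have $|\nabla^k\partial_t^jJ|\lesssim_{j,k}\tau_1\tau_2^{-j}$. Outside the
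intervals $[T_k,T_k+\tau_2]$, these derivatives are also $O(\ell^{-j})$. Moreover,
\[
\Bigl\|\int_\R(\eta_b*\Pi-\tilde S)\,dt\Bigr\|_{C^{N+5}}\le h^{10}.
\]
\end{lemma}

\begin{proof}
First replace $\Gamma_C$ by $\Gamma^*_C$. After convolution with $\eta_b$ or
$\eta_1$, the summand is smooth in $L$ at scale $b$, while the radii have spacing
$h=\ell b$. By Poisson summation, the sum over $L$ equals the integral up to
$O(h^n)$ for every $n$, with all derivatives. What remains is the mollification of
\[
\sum_e e\otimes e\sum_p\ell^6\mu_e(p+te,t)\,g_e(\cdot-p-te).
\]
The summand is smooth in $p$ at scale $\ell$ once it is convolved with $\eta_1$. The
same holds once it is integrated in $t$, because $g_e$ has a smooth density on
$e^\perp$ and moves in the direction $e$. The lattice has spacing $\ell^2$. In both
cases, Poisson summation replaces the sum by $\tilde S$ up to $O(h^n)$.

Finally, $|\Gamma_C-\Gamma^*_C|\lesssim\ell^6h\,m(L)\tau_1$. This difference and its time
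derivatives give the stated bounds on $J$. It changes the last norm by at most
$h^{-C}\tau_1$. The error $\eta_b*\tilde S-\tilde S$ is negligible, since the
moments of $\eta$ vanish.
\end{proof}

\subsection{The temporal corrector and the wake}

The error $J$ oscillates rapidly in time, and its pressure reaches outside the
cell. We cancel this far field by stresses concentrated near points.

Let $\varphi_\sigma$ be a compactly supported mollifier in time, of width $\sigma$
and with $K$ vanishing moments. Let $\sigma_i=2^{-i}\tau_1$ for $0\le i\le i_*$,
where $\sigma_{i_*}\simeq\tau_2$, and let $\sigma_{-1}=1$. Put
$J_i=(\varphi_{\sigma_i}-\varphi_{\sigma_{i-1}})*J$, with $\varphi_{\sigma_{i_*}}$
replaced by the Dirac mass. Then $\sum_iJ_i=J-\varphi_1*J$ and $\int J_i\,dt=0$.
Define
\[
B=\sum_i\sum_{p\in\ell\Z^3}\ell^3J_i(p,t)\,\eta_{r_i}(x-p),\qquad
r_i=(\tau_1\sigma_i^{4/5})^{1/3}\ge\sigma_i^{3/5}.
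\]
By Lemma~\ref{average}, the $i$th term satisfies
\begin{equation}\label{Bi}
|\nabla^k\partial_t^jB_i|\lesssim\sigma_i^{-4/5-3k/5-j}.
\end{equation}
At times farther than $10\sigma_i$ from all $T_k$, it gains a factor
$(\sigma_i/\ell)^K/\tau_1$. These parts add up to $O(h^{10})$ in $C^{N+1}$.

When $\Gamma_C$ changes, a stationary ring is left behind. We let these rings
thicken to radius $b$. Take the solution of $\dot\alpha=b\alpha/(\alpha+\tau_1)$ with
$\alpha(0)=a_0$, and round it off so that $\alpha=a_0$ near $0$ and $\alpha=b$ on
$[2,\infty)$. With $\tau_\sharp=\tau_1h^{-2}$, we have
\begin{equation}\label{alpha}
|\partial_t^j\log\alpha|\lesssim\Bigl(\frac b{\alpha+\tau_1}\Bigr)^j\quad(j\ge1),\qquad
\alpha(t)\gtrsim b(t-\tau_\sharp)\quad(t\le2).
\end{equation}
Define, on $\R^3$,
\begin{align*}
w_{\rm lin}={}&\PP\diver\int_{-\infty}^t(\eta_{a_0}*\Pi-\tilde S-B)\,dt'\\
&-\sum_C\int_{-\infty}^t\dot\Gamma_C(t')\,
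(\eta_{\alpha(t-t')}-\eta_{a_0})*u_{C(t')}\,dt' .
\end{align*}
By \eqref{circle}, $(w_{\rm lin},F_{\rm lin})$ is a flux pair, where
\begin{align}
F_{\rm lin}&\equiv\sum_C\Gamma_C\,\eta_{a_0}*\Theta_C+\tilde S+B+S_w,\label{Flin}\\
S_w&=\sum_C\int_{-\infty}^t\dot\Gamma_C(t')\,\dot\alpha\,\alpha^3\,
\mathcal D\Delta\tilde\eta_\alpha*u_{C(t')}\,dt'.\notag
\end{align}
This pair is bounded by $C_h$ in $C^{N+3}$ and vanishes for $t\le-5$.

It is also $O(h^{10})$ in $C^{N+3}$ for $|x|\ge5$ and for $t\ge6$. Indeed, for $t\ge6$,
\eqref{circle} and an integration by parts give
\[
w_{\rm lin}=\PP\diver\int_\R(\eta_b*\Pi-\tilde S)\,dt,
\]
so Lemma~\ref{average} applies. For $|x|\ge5$, the second term of $w_{\rm lin}$
vanishes. The kernels of $\PP\diver$ and of the pressure are harmonic near the
sources, so we may replace the first integrand by
\[
J-\sum_{p\in\ell\Z^3}\ell^3(J-\varphi_1*J)(p,t)\,\delta_p .
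\]
Since $J$ is smooth in $x$ at unit scale, Poisson summation replaces this by
$\varphi_1*J$ up to $O(h^n)$ for every $n$. All derivatives of $\varphi_1*J$ are
$O(\tau_1)$.

\subsection{Insertion of the blocks}

We next replace the first term of \eqref{Flin} by the quadratic term of actual
rings. Fix a grid $T'_0+\tau_2\Z$, where $T_0'$ is the last offset. A grid time $t$
is \emph{marked} for $C$ in either of two cases:
\begin{itemize}
\item $t$ is within $2\tau_2$ of some $T_k$;
\item $C(t)$ is within $C_0\tau_2$ of another circle of $Q$ or of a neighbor.
\end{itemize}
Let $t_-<t_+$ be consecutive marked times with $t_+-t_-\ge10\tau_2$. Then
$\Gamma_C$ is constant on $[t_-,t_+]$. If this constant is at least $\tau_2^{10N}$,
we use the block \eqref{block} with $\Gamma=\Gamma_C$, background $V$, and flight
$[t_-+4\tau_2,t_+-4\tau_2]$. All circles have bounded speed. So, for large $C_0$,
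the circle $C$ stays at least $\tau_2$ away from all others while
$\langle t\rangle\le3\tau_2$.

Along each circle, extend $G$ by $G_C$ to the remaining times. Add the pair
$\theta(w_{\rm lin},F_{\rm lin})$, all blocks, and all pairs $(0,\mathcal E(G))$. For
$5\le|x|\le8$, the blocks have zero velocity, and their flux is $o(\theta)$ after
subtracting a function of time from the trace.

Apply Lemma~\ref{cut} to the sum, cutting off in $6<|x|<7$ and in $6<t<7$. The
angular momentum $\int x\times\chi v$ in that lemma is $O(h^{10}\theta)$, because it
vanishes initially and its derivative is $\int x\times F\nabla\chi$. We obtain a
flux pair $(w_Q,F_Q)$ supported in $Q_8$. Inside $Q_8$ it differs from the sum by
$O(h^{10}\theta)$ in $\|\cdot\|_{N+1}$.

\subsection{Construction of the next Reynolds flow}

Transfer each $(w_Q,F_Q)$ to the torus, where the change of frame adds
$\dot X\odot w_Q$ to the flux. Add these pairs to $(u,u\otimes u+p\,\Id-R)$, and call
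the result $(\hat u,\hat F)$.

It remains to make each ring see only the background $V$. Fix a block. The field
$V$ is an Euler flow with some flux $F_V\equiv V\otimes V$. Within $\tau_2/2$ of the
circle, and for $\langle t\rangle\le\tau_2$, define a flux pair $(z,\Psi)$ by
\[
(\hat u,\hat F)=(v_a+V,\;F_a+\mathcal E(G)+F_V)+(z,\Psi).
\]
All other circles are at distance at least $\tau_2/2$ from this region. By
\eqref{A2}, \eqref{V}, and Proposition~\ref{ring}(iv),
\[
\|z\|_N\le C_hW\theta,\qquad\|z\|_{N+1}+\|\nabla z\|_{N+1}\le C_hH\theta,
\]
and the traceless part of $\Psi$ is at most $C_h\theta$ in $\|\cdot\|_N$. The equation
$\partial_tz+\diver\Psi=0$ determines the trace up to a function of time, which we
absorb in $F_V$. On the tube of half the radius, interior Schauder estimates give
\[
\|\Psi\|_{N-1}\le C_hW\theta,\qquad\|\Psi\|_N\le C_hH\theta .
\]
Since $\delta^NH\le1$, the quantity in Lemma~\ref{tube} is at most $C_hW\theta$.

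For each block, subtract from $(\hat u,\hat F)$ the pair given by
Lemma~\ref{tube}, with $I$ equal to the flight. These pairs, which we call
\emph{shields}, have disjoint supports because $\delta\ll\tau_2$. Denote the result
by $(u',F')$, and let $R'$ be the traceless part of $u'\otimes u'-F'$. Then
$(u',R')$ is a Reynolds flow that satisfies conclusion~4. For each block, in the
chart of its cell,
\begin{equation}\label{inner}
u'=v_a+V,\qquad R'=R_{\rm ring}\qquad\text{where }\rho\le3\delta,\ \langle t\rangle\le3\delta .
\end{equation}

\section{Proof of Proposition~\ref{iteration}}

\subsection{The new length and time scales}

In the chart of $Q$, let $\mathcal Z_Q$ be the union of the following sets:
\begin{itemize}
\item the moving circles $\{(x,t):x\in C(t)\}$;
\item the stationary circles $C(T_k)\times[T_k,T_k+\tau_\sharp]$;
\item the segments $\{p\}\times[-4,4]$, for $p\in\ell\Z^3$ with $|p|\le4$.
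\end{itemize}
Let $d_Q$ be $\delta$ plus the distance to $\mathcal Z_Q$ in the metric $|dx|+b|dt|$.

We record the concentrated errors as \emph{events} $(E,\phi,c)$ of three kinds.
\begin{enumerate}
\item[(a)] Each end $t_i$ of a flight gives an event. The set $E$ and the function
$\phi$ are as in \eqref{phi}, with $\vs=\ep^{8/5}+|t-t_i|$, and $c=\tau_2^{\kappa/4}$.
\item[(b)] Each marked time $t_*$ of a circle gives an event. With
$\rho=\dist(x,C(t))$, take $E=\{\rho\le10\hat a_0,\ |t-t_*|\le20\tau_2\}$. Take $\phi$ as
in \eqref{phi} with $\vs=\tau_2$, and $c=\tau_2^{\kappa/4}$.
\item[(c)] Each of the above points $p$ gives an event, with
$E=\{|x-p|\le\tau_1^{3/5},\ |t|\le4\}$, $c=\tau_1^{\kappa/4}$, and
\[
\phi=\bigl(\tau_2+\min_k|t-T_k|\bigr)^{3/5}+\bigl(|x-p|^3/\tau_1\bigr)^{3/4}.
\]
\end{enumerate}
For each event put $r_c=(c/U_0)^{3/2}$, and define $\Lambda$ and
$\tilde\Lambda\in(0,\infty]$ by
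\[
\Lambda(x,t)^{5/3}=\inf_{(x',t')\in E}
\Bigl[\bigl(\phi(x',t')^{1+\kappa}+|x-x'|\bigr)^{5/3}+c|t-t'|\Bigr],
\qquad
\tilde\Lambda=\frac\Lambda{(1-\Lambda/r_c)_+}.
\]
Then $|\nabla\Lambda|\le1$ and $|\partial_t\Lambda^{5/3}|\le c$. Also $d_Q\lesssim r_c$ wherever
$\Lambda\lesssim r_c$. On the torus, define
\begin{gather*}
d=\min\{b\,r,\ r_Qd_Q\},\qquad
\fr=\min\{d,\ r_Q\tilde\Lambda\},\\
\fU=\max\{U_0U(br/d)^\kappa,\ U_Q\,c\,\Lambda^{-2/3}\},\qquad\ft=\fr/\fU .
\end{gather*}
The extrema run over the cells whose $Q_{10}$ contains the point, and over their
events. The entries of a cell are inactive near $\partial Q_{10}$, so these
functions are Lipschitz. Let $\psi$ be the product of the functions $\psi$ of all
blocks; at most one factor differs from $1$ at any point. For a large constant
$C_1$, set
\[
r'=C_1^{-1}\fr\,\psi^{60},\qquad\tau'=C_1^{-2}\ft\,\psi^{10}.
\]
Increasing $C_1$ improves every inequality in \eqref{A1} and \eqref{A2}. It
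therefore suffices to prove them for $C_1=1$, up to constants independent of $h$.

In the units of any cell, on its $Q_{10}$,
\begin{equation}\label{basic}
\fr\lesssim\min(b,d_Q),\qquad\fU\gtrsim U_0\max\{1,(b/d_Q)^\kappa\},\qquad\ft\lesssim\ell^4 .
\end{equation}
On the set $E$ of an event, $\Lambda\le\phi^{1+\kappa}\ll r_c$ and
$c\gtrsim\phi^{5\kappa/12}$. Hence
\begin{equation}\label{onE}
\fr\lesssim\phi^{1+\kappa},\qquad\fU\gtrsim\phi^{-2/3-\kappa/4}\qquad\text{on }E.
\end{equation}
For small $\delta$, these bounds imply \eqref{hyp} for every block.

Conclusion~2 follows from \eqref{basic} and from the lower bounds on $d_Q$, $\Lambda$,
and $\psi$ in terms of $\ep$. An entry $c\Lambda^{-2/3}$ can be active only if
$\Lambda\le3r_c$, and then $\fr\lesssim\Lambda$. Since $3-2s>4/3$,
\[
\fU^2\fr^{3-2s}\lesssim U_0^2+\tau_1^{\kappa/2}
\]
in cell units. The factor $\psi$ only decreases this quantity. This proves the
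second half of conclusion~1.

\subsection{Velocity and Reynolds-stress estimates}

Call a point \emph{outer} if $\rho\ge\delta$ or $\langle t\rangle\ge\delta$ for every block.
For large $C_1$, each new $Q_{1000}$ either consists of outer points or lies in
one of the regions \eqref{inner}.

\emph{Slow variation.}
At outer points, $\psi=1$, and the new scales have lower bounds independent of
$\theta$. In the chart of a cell, the velocity $u'$ and its derivatives tend to
zero with $\theta$. So the transport term can be ignored. We have
\[
|\nabla d_Q|\le1,\quad|\partial_td_Q|\le b\le U_0,\quad
|\nabla\log\Lambda|\le\Lambda^{-1},\quad|\partial_t\log\Lambda|\le c\Lambda^{-5/3}.
\]
An entry $\tilde\Lambda$ is active only where $\tilde\Lambda\lesssim d_Q\lesssim r_c$, and there
its logarithmic derivatives are comparable to those of $\Lambda$. This proves
\eqref{A1} at outer points.

In the region \eqref{inner}, consider first the events at the ends of the flight
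itself. The function $f=\min(\phi,C_0\tau_2^{3/5})^{1+\kappa}$ satisfies
$|\nabla f|\le1$ and $|\partial_tf^{5/3}|\le c$. Hence $\Lambda=\phi^{1+\kappa}$ on $E$.
The logarithmic derivatives of $\phi$ and $\psi$ with respect to $\rho$ are
$O(1/(\rho+a+\ep))$. Those with respect to $\vs$ are $O(1/\tau')$. All other entries
have logarithmic gradient $O(1/\delta)$. Now \eqref{A1} follows from
$\tau'(1+|v_a|)\lesssim\rho+a+\ep$, together with $v_a=o(1)$ when $a\ge\delta$.

\emph{The region \eqref{inner}.}
Here \eqref{A2} follows from Proposition~\ref{blockest} and \eqref{V}. Indeed,
the time derivative in a new cell is $\tau'D-w\cdot\nabla$, where $w$ is the rescaled
velocity. Since $w(0,t)=0$, induction on the number of derivatives converts
\eqref{blockbounds} into bounds in the new chart.

\emph{Velocity at outer points.}
Here it suffices to estimate the derivatives $\fr\nabla$ and $\ft\partial_t$ in an old
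chart. The old velocity satisfies \eqref{A2}, because $\fr,\ft\le1$. The terms
$\theta w_{\rm lin}$ and $\eta_{a_0}*v$, and the cutoff corrections, are bounded by
$C_h\theta\le W\theta$ in the required norms.

At each time there are at most $h^{-C}$ blocks. By Proposition~\ref{blockest} and
\eqref{basic}, the fields $v_a$ contribute at most $h^{-C}\theta\le W\theta$ to the
rescaled vorticity. They contribute at most $C_h\delta^{-2}\theta\le H\theta$ to the
rescaled gradient.

On the support of a shield, $d_Q\lesssim\delta$. By \eqref{basic} we then have
$\fr\lesssim\delta$, and $\fU\ge C_hW$ if $\delta$ is small. The shield therefore contributes
$\ft\,C_hW\theta/\delta\lesssim\theta$ to the rescaled gradient. Its flux is at most
$C_hW\theta\le\theta\fU^2$.

\emph{Stress at outer points.}
All quadratic terms are $o(\theta)$. By \eqref{S0}, \eqref{Flin}, and
Proposition~\ref{ring}(iv), the rest of $R'$ consists of the shields and the
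following terms. We must bound each of them by $\theta\fU^2$, with derivatives
$\fr\nabla$ and $\ft\partial_t$.

\begin{enumerate}
\item The term $\theta S_0$ and the cutoff corrections are $O(h^{10}\theta)$, since
$\fr,\ft\le\ell$ and $\ell^N\le h^{10}$.

\item Each circle contributes $R_{\rm ring}+o(\theta)$ within $2\tau_2$ of a flight,
and the negative of \eqref{gap} at other times. In the second case, either a marked
time is within $10\tau_2$, or $\Gamma_C$ is a constant below $\tau_2^{10N}$ and the
term is negligible. We apply Proposition~\ref{blockest}, the remark after it, and
\eqref{onE}. The factor $\tau_2^{\kappa/20}$ absorbs the number of circles.

\item Where $B_i$ is not negligible, an event of kind (c) has
$\phi\lesssim\sigma_i^{3/5}$. The bound for $\theta B$ follows from \eqref{Bi} and
\eqref{onE} by summing a geometric series.

\item The integrand of $S_w$ is supported within $\alpha=\alpha(t-t')$ of $C(t')$. Its
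size is
\[
|\dot\Gamma_C|\,\dot\alpha/\alpha\lesssim|\dot\Gamma_C|\,b/(\alpha+\tau_1).
\]
Fix $(x,t)$ and $C$. The circle has unit speed and $\dot\alpha\lesssim b$. So the
contributing times $t'$ have comparable values of $\alpha$ and lie in an interval of
length $O(\alpha)$. On that interval, $\int|\dot\Gamma_C|\lesssim h(\alpha+\tau_1)$. Each circle
therefore contributes $O(hb)$, and at most $O(\ell^{-6}b/h)$ circles contribute. By
\eqref{alpha}, $d_Q\lesssim\alpha$ on the support. Thus
\[
|\nabla^k\partial_t^jS_w|\lesssim\ell^{-6}b^2\,d_Q^{-k}(b/d_Q)^j
\lesssim U_0^2\,\fr^{-k}\ft^{-j}.
\]
\end{enumerate}
This proves that the new flow is admissible.

\emph{The increment.}
In cell units, the increment belonging to $Q$, including its shields, is
supported in $Q_8$ and has zero mean. Its $C^1$ norm is bounded by a constant
depending only on $s$. On the torus, its squared $H^s$ norm is therefore at most
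$C_*A_Q$. It is also the divergence of a field supported in $Q_9$ whose squared
$L^2$ norm is at most $C_*r_Q^{2+2s}A_Q$. The supports have bounded overlap, so
these squared norms add up to a constant factor; for $H^s$, use the Gagliardo
seminorm. Conclusion~3 now follows from \eqref{sumA}.

\subsection{The cost and the choice of offsets}\label{sec:offsets}

The factor $\psi$ multiplies the cost density by $\psi^{100-120s}\le1$, so we ignore
it. Put $\beta=4/3+2s=3-200\kappa$. By considering the smallest active $\Lambda$ at a
point, we obtain, in cell units,
\begin{equation}\label{density}
\fU^2\fr^{-2s}\lesssim U_0^2b^{2\kappa}d^{-2s-2\kappa}
+\sum_{\rm events}\mathbf 1_{\{\Lambda\le3r_c\}}\Lambda^{-\beta}
\Bigl(1+(\Lambda/d)^{2s+2\kappa}\Bigr).
\end{equation}

\emph{The first term.}
Fix a time. One moving circle contributes to $\{d_Q\le\lambda\}$ a band of thickness
$O(\lambda)$ and height $O(\lambda/b)$. There are $O(\ell^{-6}/h)$ circles. The
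stationary circles lie within $\tau_\sharp$ of the moving ones, and only $h^{-C}$ of
them have $|t-T_k|\le2\tau_\sharp$. Hence
\[
|\{d_Q\le\lambda\}|\lesssim\ell^{-7}(\lambda/b)^2\quad(\tau_\sharp\le\lambda\le b),\qquad
|\{d_Q\le\lambda\}|\le h^{-C}\lambda^2\quad(\lambda\le\tau_\sharp).
\]
Since $2s+2\kappa<5/3$, the spatial integral of the first term over a cell is
\[
\lesssim\ell^{-15}b^{2-2s}+h^{-C}\tau_\sharp^{1/3}\le h^{1/4}.
\]
Outside the cells, the cost density is multiplied by $U_0^2b^{-2s}\le h^{1/4}$.

\emph{The events.}
At a fixed time, $d$ is bounded below by $h^C$ times the distance to a union of
$h^{-C}$ circles and points. The last factor in \eqref{density} therefore has
average at most $h^{-C}$ on every ball $B(x,\Lambda(x)/2)$. It remains to estimate
\[
\mathcal J(t)=\int\mathbf 1_{\{\Lambda\le6r_c\}}\Lambda^{-\beta}\,dx
\]
for each event. Let $\lambda\le6r_c$ and $\hat\lambda=\lambda^{1/(1+\kappa)}$.

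Consider an event of kind (a) or (b) at time $t_*$. Suppose first that
$\lambda\le\hat a_0$, so that $c^{-1}\le\lambda^{-\kappa}$. By \eqref{phi}, and up to factors
$h^{-C}$, the set $\{\Lambda\le\lambda\}$ lies in
\[
\{\rho\le\hat\lambda^{5/6},\ |t-t_*|\le\hat\lambda^{4/3}/c\}\ \cup\
\{\rho\le\hat\lambda^{2/3},\ |t-t_*|\le\hat\lambda^{5/3}/c\}.
\]
Both sets have space--time measure $O(\hat\lambda^3/c)$. If instead $\lambda\ge\hat a_0$,
the set lies in $\{\rho+|t-t_*|\le h^{-C}\lambda\}$. In each case the measure is at most
$h^{-C}\lambda^{3-5\kappa}$. Now $\beta<3-5\kappa$; this is where $s<5/6$ is essential.
Summing over dyadic $\lambda$ gives
\[
\mathcal J(t)\le f(t-t_*),\qquad\int_\R f\le h^{-C}r_c^\kappa,
\]
for a bounded function $f$ that depends only on the parameters.

Consider an event of kind (c). For $\lambda\le\tau_1^{3/5}$, the set $\{\Lambda\le\lambda\}$ lies
in a ball of volume $O(\tau_1\hat\lambda^{4/3})$, at times within $O(\hat\lambda^{5/3}/c)$ of
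some $T_k$. For larger $\lambda$, it lies in a ball of radius $O(\lambda)$. Thus
$\mathcal J(t)$ is at most a fixed bounded $\tau_1$-periodic function of $t-T_0$, whose
mean is at most $h^{-C}r_c^\kappa$.

Let $Y_Q(t)$ be $h^{-C}$ times the sum of these majorants over the events of $Q$,
and let it be zero at times that $Q_{10}$ does not meet. We have shown that
\begin{equation}\label{costY}
\mathcal C'(t)\lesssim h^{1/4}\mathsf C+\sum_QA_QY_Q(t),\qquad0\le Y_Q\le C_2,
\end{equation}
where $C_2$ depends only on $s$.

\emph{Random offsets.}
Choose all offsets $z_e$, $T_0$, and $T_0'$ independently and uniformly, for all
cells. Fix a circle $C$, a time, and a circle $C'$ from another direction or
another cell. The difference set $C'-C$ is a Lipschitz image of a two-dimensional
torus. So the two circles are within $C_0\tau_2$ of each other with probability at
most $h^{-C}\tau_2$. A given time is within $2\tau_2$ of some $T_k$ with probability
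$4\tau_2/\tau_1$.

After averaging in $T_0'$, the marked times therefore have expected density at
most $h^{-C}/\tau_1$. Each end of a flight is at distance $4\tau_2$ from a marked
time. Consequently,
\[
\mathbb E\,Y_Q(t)\le h^{-C}\bigl(\tau_1^{\kappa^2/4}+\tau_1^{-1}\tau_2^{\kappa^2/4}\bigr)\le h,
\]
by the choice of $n_1$ and $n_2$.

The variable $Y_Q$ depends only on the offsets of $Q$ and its neighbors. We can
therefore split the cells into a bounded number of classes, within each of which
the $Y_Q$ are independent. For independent variables $0\le X_j\le m$,
\[
\mathbb E\exp\Bigl(\sum X_j/m\Bigr)\le\exp\Bigl(2\sum\mathbb EX_j/m\Bigr).
\]
Apply this to each class with $m=C_2\mathsf A$, and use \eqref{sumA} and
\eqref{costY}. For small $h$ and each fixed $t$,
\[
\operatorname{Prob}\{\mathcal C'(t)>\mathsf C/4\}
\le C_0\exp\Bigl(-\frac{\mathsf C}{C_0C_2\mathsf A}\Bigr).
\]
By \eqref{A1} for the new flow and $\diver u'=0$, the function $\log\mathcal C'$ has
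Lipschitz constant at most $1/\inf\tau'$. It thus suffices to have
$\mathcal C'\le\mathsf C/4$ on a net in $[0,1]$ of spacing $\inf\tau'/2$; at other times all
$Y_Q$ vanish. For large $C_*$, the hypothesis on $\inf\tau$ makes the total
probability of failure less than one. Some choice of offsets therefore gives
$\mathcal C'\le\mathsf C/2$ at all times. This completes the proof of
Proposition~\ref{iteration}. \qed

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Extend $u_0$ to a smooth divergence-free field with compact support in time. For
$0\le t\le1$, set
\[
R_0=\mathcal D\Delta^{-1}\PP\bigl(\partial_tu_0+\diver(u_0\otimes u_0)\bigr),
\]
and set $R_0=0$ otherwise. Then $R_0$ vanishes outside $\mathcal I$. Fix a constant
$U$ so large that $\sup|R_0|\le\theta U^2/2$. For all sufficiently small constants
$r_0$, the scales $r_0$ and $r_0/U$ make $(u_0,R_0)$ admissible. Put
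\[
\mathsf C_q=2^{-q}U^2r_0^{-2s},\qquad\mathsf A_q=4^{-q}U^2r_0^{3-2s}.
\]
After $q$ steps, the time scale lies between $C_*^{-q}r_0/U$ and $2^{-q}r_0/U$. For
small $r_0$,
\[
C_*^{-q}r_0/U\ge C_*\exp\bigl(-2^qr_0^{-3}/C_*\bigr)\qquad\text{for all }q\ge0 .
\]
The time supports grow by at most $40r_0/U$ in total. So
Proposition~\ref{iteration} can be applied indefinitely.

The resulting velocities satisfy $\|u_{q+1}-u_q\|_{C_tH^s}^2\le C_*\mathsf C_q$. They
converge in $C_tH^s$ to a field $u$. By \eqref{A2},
$\|R_q\|_{L^\infty_tL^1_x}\le\theta\,\mathsf C_q\to0$, so $u$ is a weak solution. It equals
$u_0$ at times farther than $40r_0/U$ from $\mathcal I$. Finally,
\[
\|u-u_0\|_{C_tH^{-1}}\le\sum_{q\ge0}\bigl(C_*r_0^{2+2s}\mathsf C_q\bigr)^{1/2}
\le4C_*^{1/2}Ur_0 .
\]
Taking $r_0$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
If $\alpha\ge3/p-2/3$, then $W^{\alpha,p}\subset B^{1/3}_{3,3}$. Weak solutions in
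$L^3_tB^{1/3}_{3,3}$ conserve energy by \cite{CCFS}, whose proof applies unchanged
on the torus.

If $\alpha<3/p-2/3$, then $H^s\subset W^{\alpha,p}$ for some $s<5/6$. Apply
Theorem~\ref{main} to $u_0=\chi(t)(\sin2\pi x_2,0,0)$, where $\chi=1$ near $t=0$ and
$\chi=0$ near $t=1$. The solution has energy $1/4$ at time zero and vanishes at
time one.
\end{proof}

\section{Limitations and further directions}

\paragraph{Admissibility.}
We do not prove that the energy of these solutions is monotone, or that they
satisfy the local energy inequality. It would be natural to combine the
construction with the methods of \cite{GKN}.

\paragraph{The endpoint.}
The constants deteriorate rapidly as $s\uparrow5/6$. The argument says nothing about
$L^\infty_tB^{5/6}_{2,\infty}$, a class that the conservation theorem of \cite{CCFS}
does not cover either.

\paragraph{Viscosity.}
Smoothing the wakes produces cells whose circulation $Ur$ tends to zero. A fixed
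viscosity would eventually dominate in those cells, so the scheme does not apply
to the Navier--Stokes equations in its present form.

\end{document}
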